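# Convergence of V- and X-shape initial waves to exact soliton solutions of the KP equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kao and Kodama found numerically that solutions of the KP equation with V- and X-shape initial waves approach exact soliton solutions in a local $L^2$-sense. We prove this convergence for all amplitudes and angles outside some critical curves. It is uniform and exponentially fast on moving discs whose radii grow linearly in time. For V-shape waves we obtain the limit in closed form, including the phases that were previously fitted to simulations. We also prove that every regular multi-line soliton is locally asymptotically stable under exponentially localized perturbations of arbitrary size. The proofs combine the Airy path integral of Quastel and Rodriguez with a determinant formula based at an arbitrary soliton solution.

## 1. Introduction

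For the KdV equation, inverse scattering shows that a decaying initial wave resolves into solitons and radiation. The corresponding problem for the Kadomtsev–Petviashvili (KP-II) equation is harder, because its solitons are webs of infinite lines [1]. Kodama, Oikawa and Tsuji [2] and Kao and Kodama [3] simulated initial waves made of two line-solitons in a V or an X. They observed local convergence to an exact solution whose type is predicted by a chord diagram. In [3] the phases of this solution were determined by numerical minimization. These problems, which include Mach reflection, have since been analysed by formal modulation theory [4, 5, 6].

Rigorous stability results have concerned small perturbations. Mizumachi proved the nonlinear stability of one line-soliton and described its phase shift [7]. He also obtained linear stability results for elastic two-soliton solutions [8] and for Y-solitons [9]. Wu [10] proved $L^\infty$-stability of multi-line solitons by inverse scattering. Their asymptotic stability is listed as open in [11]. Recently Quastel and Rodriguez [12] solved the initial value problem for large non-decaying data by an expectation over the Airy line ensemble. Their representation is our starting point.

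In this paper we prove three results.

- V-shape waves converge near the interaction to an explicit soliton solution. This covers all six cases (a)–(f) of [3].
- X-shape waves converge to solutions of O-, T- or P-type. This covers the cases (g)–(j) of [3].
- An exponentially localized perturbation of any regular soliton solution, however large, leaves only phase shifts in the soliton region. Finitely many lines of velocities are excepted.

Section 2 collects the background. Section 3 gives an exact formula for the effect of a perturbation on a soliton $\tau$-function, and Section 4 analyses it for large time. The three theorems are stated and proved in Section 5.

## 2. Background

### 2.1. The KP equation and its soliton solutions

We consider
$$\partial_x(4\partial_tu+6u\partial_xu+\partial_x^3u)+3\partial_y^2u=0. \tag{2.1}$$
For $Z=(x,y,t)$ put $\theta(k;Z)=kx+k^2y-k^3t$ and $E(k)=e^{\theta(k;Z)}$. Fix $k_1<\dots<k_M$ and write $E_j=E(k_j)$.

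Let $A=(a_{nj})$ be an $N\times M$ matrix of rank $N$, with row space $\mathcal V$ and maximal minors $\Delta_I\ge0$. We take $A$ irreducible: it has no zero column, and $\mathcal V$ contains no coordinate vector. The associated soliton solution is [1]
$$u_A=2\partial_x^2\ln\tau_A,\qquad \tau_A=\sum_{|I|=N}\Delta_I\prod_{i<j\text{ in }I}(k_j-k_i)\prod_{i\in I}E_i .$$
Let $\mu_I$ be the $I$-th term divided by $\tau_A$. Then $u_A$ is twice the variance of $\sum_{i\in I}k_i$ under the weights $\mu_I$. Dropping terms of total weight $\epsilon$ therefore changes $u_A$ by $O(\epsilon)$.

Points of the initial plane are written $z=(r,s)$ and identified with $(r,s,0)$. For $k<k'<k''$ we have, on this plane and for some $\delta>0$,
$$\frac{E(k)}{E(k')}=e^{-(k'-k)(r+(k+k')s)},\qquad E(k')^{\pm1}\le e^{-\delta|z|}\big(E(k)^{\pm1}+E(k'')^{\pm1}\big)\quad(\pm s\ge0). \tag{2.2}$$

### 2.2. Wave functions and notation

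For a bounded potential $f$, let $U_f(z,z')\ge0$ be the fundamental solution of $\partial_s-\partial_r^2-f$, vanishing for $s\le s'$. We write $U_f(s,s')$ for the propagator, $U_A$ for $U_{u_A}$, and $\langle f,g\rangle=\int fg\,dr$. Contour integrals run upward along vertical lines, and $dk$, $dl$ include the factor $1/2\pi i$.

With $P_I(k)=\prod_{i\in I}(k-k_i)$, the wave function, its dual and the Cauchy kernel are
$$\psi(k)=E(k)\sum_I\mu_IP_I(k),\qquad \psi^*(k)=\frac1{E(k)}\sum_I\frac{\mu_I}{P_I(k)},$$
$$\omega(l,k)=\frac{E(l)}{(k-l)E(k)}\sum_I\mu_I\frac{P_I(l)}{P_I(k)}.$$
It is classical that $\psi$ solves the heat equation with potential $u_A$, that $\psi^*$ solves the adjoint equation, and that $\partial_x\omega=-\psi(l)\psi^*(k)$; see [13, 14].

Put $\psi_j=\psi(k_j)$, $\psi_j^*=\operatorname{Res}_{k_j}\psi^*$ and $\omega_j(l)=\operatorname{Res}_{k=k_j}\omega(l,k)$. The last function extends to an entire function of $l$, and we set
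$$\Omega_{ij}=\omega_j(k_i)=-\frac{E_i}{E_j}\sum_{I\ni j}\mu_I\prod_{n\in I\setminus j}\frac{k_i-k_n}{k_j-k_n}. \tag{2.3}$$
We shall use the relations
$$(\psi_j)_j\in\mathcal V^\perp,\quad(\psi_j^*)_j\in\mathcal V,\quad(\omega(k_i,k))_i\in\mathcal V^\perp,\quad(\omega_j(l))_j\in\mathcal V. \tag{2.4}$$
The first holds because $\tau_A\psi$ is the Wronskian of the functions $\sum_ja_{nj}E_j$ and $E(k)$. For the second, $\tau_AE(k)\psi^*(k)$ is the determinant with entries $\sum_ja_{nj}k_j^mE_j/(k-k_j)$, $0\le m<N$. Column operations remove $k$ from every column but the first, and we expand along that column. The other two follow by applying these identities to $A\operatorname{diag}((k-k_j)^{-1})$ and $A\operatorname{diag}(l-k_j)$.

By (2.4), the rows of $\Omega$ lie in $\mathcal V$. Taking residues in the third relation shows that the columns of $1+\Omega$ lie in $\mathcal V^\perp$. Thus $-\Omega$, acting on row vectors, is a projection onto $\mathcal V$.

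### 2.3. The initial value problem

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble and $b=(3t)^{1/3}$. Define
$$\mathcal L(f)=\sum_i\int f\Big(x+\frac{(s-y)^2}{b^3}-b\,\mathcal A_i\Big(\frac{s-y}{b^2}\Big),\,s\Big)ds,\qquad \tau[f](Z)=\mathbb E\,e^{\mathcal L(f)} .$$
Let $w(z)=\min(1,e^{-\delta(r-C_0|s|)})$, with $\delta$ small and $C_0$ large. We use three results of [12], whose variables $(\phi,t,x,r)$ are our $(-u,3t,y,x)$.

- **(Q1)** If $u_0\in C^5$ and its derivatives of order at most five are $O(w)$, then $u=2\partial_x^2\ln\tau[u_0]$ is a classical solution of (2.1) for $t>0$. It tends to $u_0$ in distributions as $t\downarrow0$ [12, Theorem 1.4(iii)].
- **(Q2)** $\tau[u_A]$ equals $\tau_A$ divided by its dominant term as $x\to+\infty$ [12, §1.1].
- **(Q3)** For $v\in C_c(\mathbb R^2)$, formula (3.2) below holds with zero background, that is, with $u_A=0$, $\psi=E$, $\psi^*=1/E$ and $\omega=E(l)/((k-l)E(k))$ [12, Theorem 2.1].

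We call $u_0$ *admissible* if $\partial_r^nu_0=O(w)$ for $n\le3$. We call it *localized* if these derivatives are $O(e^{-\delta|z|})$. For admissible $u_0$, "the solution" always means $u=2\partial_x^2\ln\tau[u_0]$.

A V with a sharp corner is admissible but not smooth. By the next lemma and dominated convergence, its solution is the limit of the classical solutions with mollified data. Our theorems also apply directly to V-shapes with a smoothed corner.

**Lemma 2.1.** *All exponential moments of $\mathcal L(w)$ are finite, locally uniformly in $Z$ for $t>0$. There is an $n$ such that, for $t\ge1$, $|x|+|y|\le Ct$, $f,g=O(w)$, $0\le\epsilon\le1$ and admissible $u_0$,*
$$|\ln\tau[f+\epsilon g]-\ln\tau[f]|\le C\epsilon t^n,\qquad|\partial_x^3\ln\tau[u_0]|\le Ct^n .$$

*Proof.* Let $\mathcal N$ count the points of the Airy point process. The Airy kernel is entire, and is $O(e^{C(1+|a|)})$ when both arguments are within distance 3 of $a\in\mathbb R$. Take divided differences in the rows and columns of the correlation determinant and apply Cauchy's estimate. This bounds the $m$-point function on $[a,a+1]$ by $m!\,e^{Cm(1+|a|)}2^{-m^2}$. Hence, for $\beta\ge0$,
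$$\ln\mathbb Ee^{\beta\mathcal N[a,a+1]}\le C(1+\beta+|a|)^2 .$$
For $a\ge0$ we also have $\ln\mathbb Ee^{\beta\mathcal N[a,\infty)}\le e^\beta\,\mathbb E\mathcal N[a,\infty)\le Ce^{\beta-a^{3/2}}$. By Hölder's inequality, $\ln\mathbb Ee^{\beta\mathcal N[a,\infty)}$ is always at most $C(1+\beta+a_-)^4$, and it is at most $C$ if $a\ge\beta^{2/3}$.

Write $w=\int_0^\infty\delta e^{-\delta h}\mathbf 1_{r\le C_0|s|+h}\,dh$. Apply the convexity of $\ln\mathbb E\exp$ with the probability measure $\delta e^{-\delta h}\,dh\,ds/(\pi(1+s^2))$. The resulting terms have
$$\beta=O(1+s^2),\qquad ba=x+(s-y)^2/b^3-C_0|s|-h .$$
They are bounded when $|s|\ge Ct^2$ and $h\le|s|$, and are polynomially bounded in $t$ and $h$ otherwise. So $\ln\mathbb Ee^{C\mathcal L(w)}$ is locally bounded and grows at most polynomially in $t$.

The first inequality now follows from convexity in $\epsilon$. The derivative $\partial_x^3\ln\tau[u_0]$ is a polynomial in moments of the variables $\mathcal L(\partial_r^mu_0)$ under the law tilted by $e^{\mathcal L(u_0)}$. Under that law $e^{\mathcal L(w)}$ has mean $\tau[u_0+w]/\tau[u_0]$, so Jensen's inequality bounds these moments polynomially. ∎

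We say that $u$ **converges to $\tilde u$ along the velocity $(X,Y)$** if, for some $\eta,c,C>0$,
$$|u-\tilde u|\le Ce^{-ct}\quad\text{on}\quad D^t=\{|(x,y)-t(X,Y)|\le\eta t\},\qquad t\ge1 .$$
On unit intervals, $\|F''\|_\infty\le C\|F\|_\infty^{1/3}(\|F\|_\infty+\|F'''\|_\infty)^{2/3}$. By Lemma 2.1, convergence to a soliton solution therefore follows once the logarithms of the two $\tau$-functions, suitably normalized, differ by $O(e^{-ct})$ on such discs.

## 3. An exact formula near a soliton solution

Fix $Z$ with $t>0$. Put $\theta_z(k)=\theta(k;Z)-\theta(k;z)$ and $\hat k(s)=(y-s)/3t$. For real $\kappa,\beta$,
$$\operatorname{Re}\theta_z(\kappa+i\beta)=\theta_z(\kappa)+3t(\kappa-\hat k(s))\beta^2. \tag{3.1}$$
With $\omega$ evaluated at $Z$, we can therefore define the smooth kernel
$$R(z,z')=\iint\psi(k;z)\,\omega(l,k)\,\psi^*(l;z')\,dk\,dl ,$$
where $\operatorname{Re}k>\max(k_M,\hat k(s))$ and $\operatorname{Re}l<\min(k_1,\hat k(s'))$.

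**Proposition 3.1.** *Let $v$ be bounded and supported in a compact set $Q$. Then*
$$\frac{\tau[u_A+v]}{\tau[u_A]}=\det(1+T_vR)_{L^2(Q)},\qquad T_v=v+vU_{u_A+v}v. \tag{3.2}$$

*Proof.* Put $K_A=R-U_A$, and let $K_0$ be the same kernel for zero background. We show that $K_A$ is the resolvent of $K_0$ with potential $u_A$.

*Step 1: the heat kernel.* For $s>s'$,
$$U_A(z,z')=\int_{\operatorname{Re}k>k_M}\psi(k;z)\psi^*(k;z')\,dk. \tag{3.3}$$
Indeed, the right side solves the heat equation. At $s=s'$ it is $\delta(r-r')$ plus a function. This function vanishes for $r<r'$ on closing the contour to the right. For $r>r'$ it equals $\sum_j\psi_j(z)\psi_j^*(z')$, which is zero by (2.4).

*Step 2: growth.* Introduce
$$\sigma=(s-y)/b^2,\qquad a=\big(x-r+(s-y)^2/b^3\big)/b,\qquad G(z)=e^{-\theta_z(\hat k(s))}.$$
For $f\in C_c^\infty$ let $\varphi=K_Af$. Then $(\partial_s-\partial_r^2-u_A)\varphi=-f$, and
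$$\varphi=\int\psi(k;z)\big(h(k)-\hat f_s(k)\big)dk,$$
$$\hat f_s(k)=\int_{s'<s}\psi^*(k;z')f(z')\,dz',\qquad h(k)=\int\omega(l,k)\hat f_\infty(l)\,dl .$$
Move the $k$-line to $\kappa=\hat k(s)+\vartheta$, where $0\le\vartheta\le1$, and let $d=\operatorname{dist}(\kappa,\{k_j\})$. We keep the $l$-line in a fixed bounded range far to the left, at distance at least 1 from $\kappa$. It is crossed only when $s$ lies above the support of $f$. In that case the residue at $k=l$ cancels $\hat f_s=\hat f_\infty$. So the term $\hat f_s$ survives only for bounded $s$.

By (3.1) and Plancherel's theorem, $e^{\theta_z(\kappa)}$ times the new line integral has $L^2(dr)$-norm at most $C(1+d^{-1/2})$. The residues of $h-\hat f_s$ at the $k_j$ form a vector $\rho\in\mathcal V$. They contribute
$$\sum_{k_j>\kappa}\rho_j\psi_j=-\sum_{k_j<\kappa}\rho_j\psi_j .$$
This vanishes for large $|s|$ and is $O(e^{\kappa r-d|r|})$ otherwise. Hence
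$$\|e^{\vartheta ba}\varphi/G\|_{L^2(dr)}\le C(1+d^{-1/2}).$$
With $\vartheta=0$, we see that $\|\varphi/G\|_{L^2(dr)}$ is locally integrable in $s$ and bounded at infinity. With $\vartheta\in[\delta/2,\delta]$ chosen away from the poles, we see that $\|w\varphi/G\|_{L^2(dr)}\le Ce^{-cs^2}$. We choose $w$ so that $u_A=O(w^2)$.

*Step 3: the resolvent identity.* From now on all operators are conjugated by $G$. With $\mathsf H=-\partial_a^2+a$, the operator $\partial_s-\partial_r^2$ becomes $b^{-2}(\partial_\sigma+\mathsf H)$. The operator $K_0$ becomes $b^2$ times the extended Airy kernel
$$e^{-(\sigma-\sigma')\mathsf H}\big(\mathbf 1_{\mathsf H<0}\mathbf 1_{\sigma<\sigma'}-\mathbf 1_{\mathsf H>0}\mathbf 1_{\sigma>\sigma'}\big).$$
By Step 2, $\varphi-K_0(f-u_A\varphi)$ is annihilated by $\partial_\sigma+\mathsf H$ and is bounded in $L^2(da)$ as $\sigma\to\pm\infty$. Zero is not an eigenvalue of $\mathsf H$, so this function vanishes by the spectral theorem. Thus
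$$K_Af=K_0f-K_0u_AK_Af. \tag{3.4}$$

*Step 4: compactness.* The integral $\int w^2d\sigma$ is $O((1+a)^{1/2})$ for $a>0$ and decays exponentially for $a<0$. The part of $K_0$ with $|\mathsf H|\le1$ has kernel bounded by $C\int_{-1}^1|\mathrm{Ai}(a-\lambda)\mathrm{Ai}(a'-\lambda)|\,d\lambda$. It is therefore Hilbert–Schmidt between two factors $w$.

The remaining part $\mathsf m$ is a bounded normal operator, and $w\mathsf m^2$ is Hilbert–Schmidt because
$$\int_{|\lambda|>1}\mathrm{Ai}^2(a-\lambda)|\lambda|^{-3}d\lambda\le C(1+a_+)^{-2}.$$
By functional calculus $w\mathsf m$ is compact, and hence so is $\mathsf T=wK_0w$. The same integral with $|\lambda|^{-1}$ is locally bounded in $a$, so $\mathbf 1_QK_0w$ and $wK_0\mathbf 1_Q$ are Hilbert–Schmidt.

Let $g=u_A/w^2$. The Fredholm operator $1+\mathsf Tg$ has closed range, which by (3.4) contains the range of $\mathsf T$. It is therefore onto, and so invertible.

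*Step 5: determinants.* Put $u_n=u_A\mathbf 1_{|z|<n}$, $g_n=u_n/w^2$ and
$$K_n=K_0(1+u_nK_0)^{-1}=K_0-K_0wg_n(1+\mathsf Tg_n)^{-1}wK_0 .$$
By Step 4 and (3.4), $K_n-K_A\to0$ in trace norm on $L^2(Q)$.

We use the rule $\det_2((1+S)(1+S'))=\det_2(1+S)\det_2(1+S')e^{-\operatorname{tr}SS'}$, and the fact that $\det_2(1+S)=1$ for Volterra $S$ [15]. They give
$$\det(1+T_vR)={\det}_2(1+vK_A)\,e^{\operatorname{tr}vR}.$$
Statement (Q3) extends to bounded, compactly supported potentials by dominated convergence. The same rule then gives
$$\tau[u_n+v]/\tau[u_n]={\det}_2(1+vK_n)\,e^{\operatorname{tr}v(K_n+U_0)} .$$
Let $n\to\infty$. The operator $v(U_A-U_0)=vR-v(K_A+U_0)$ is trace class and Volterra, so its trace is zero. This proves (3.2). ∎

## 4. Asymptotic analysis

Fix $(X,Y)$ with $X+Y^2/3>0$, and put $\Theta(k)=Xk+Yk^2-k^3$. This cubic has critical points $\kappa_-<k_*<\kappa_+$, where $k_*=Y/3$. The $[i,j]$-soliton travels along the velocities with $\Theta(k_i)=\Theta(k_j)$, and all of these lie in this region.

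Estimates below are uniform for $(x,y)\in D^t$. A constant $C$ in an exponent never depends on the small parameters, and $\eta$ is always chosen last. If $F$ has rank at most $M$ and $\|S\|_1\le1$, expansion in exterior powers gives
$$|\det(1+F+S)-\det(1+F)|\le C(1+\|F\|)^M\|S\|_1. \tag{4.1}$$

### 4.1. Reduction to a finite-rank kernel

Moving the contours of $R$ to the critical points produces residues that can be exponentially large. We show that total non-negativity makes them cancel.

Let $\Theta(\kappa_-)<h<\Theta(\kappa_+)$. The three roots of $\Theta=h$ divide the real line into four open intervals. Let $H_1<L_1<H_2<L_2$ be the sets of indices $j$ with $k_j$ in these intervals. Thus $\Theta>h$ on $H=H_1\cup H_2$ and $\Theta<h$ on $L=L_1\cup L_2$. Let $\Lambda$ be the set of the remaining indices, so that $|\Lambda|\le3$.

A subspace *splits over* $(J,J')$ if each of its vectors agrees on $J$ with one of its vectors that vanishes on $J'$. We call $h$ a *splitting level* if $\mathcal V$ splits over $(H_1,H_2)$ and $\mathcal V^\perp$ splits over $(L_2,L_1)$. The next lemma is a variant of the non-crossing property of positroids [16].

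**Lemma 4.1.** *If $\Theta'(k_j)\ne0$ for every $j$, then a splitting level exists.*

*Proof.* Suppose first that $\Lambda=\emptyset$. We claim that at least one of the two splittings holds.

Choose $I$ with $\Delta_I>0$ and $|I\cap H|$ maximal. Reduce $A$ so that the columns $I$ form the identity, and label the rows by $I$. By maximality, the rows in $L$ vanish on $H$. If both splittings fail, there are non-zero entries $a_{ij}$ and $a_{i'j'}$ such that $\{i,j\}$ meets both $H_1$ and $H_2$, and $\{i',j'\}$ meets both $L_1$ and $L_2$.

These two pairs cross. Suppressing the common indices $I\setminus\{i,i'\}$, the Plücker relation reads
$$\Delta_{ij}\Delta_{i'j'}=\Delta_{ii'}\Delta_{jj'}+\Delta_{ij'}\Delta_{ji'} .$$
The left side vanishes by maximality, while the last product is positive. This contradiction proves the claim.

The values $\Theta(k_j)$ divide the range of $h$ into open intervals. On the lowest one $L_1=\emptyset$, so $\mathcal V^\perp$ splits. On the highest one $H_2=\emptyset$, so $\mathcal V$ splits. Take the first interval on which $\mathcal V$ splits. If it is the lowest, any of its points is a splitting level. Otherwise $\mathcal V^\perp$ splits on the preceding interval, and the common endpoint is a splitting level. ∎

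Define $\mu^0_I$ and $\Omega^0$ by keeping only the non-zero terms of $\tau_A$ that maximize $\sum_{i\in I}\Theta(k_i)$. These terms belong to the subspace
$$\mathcal V^0=\lim_{T\to\infty}\mathcal V\operatorname{diag}(e^{T\Theta(k_j)}),$$
which is the direct sum of its parts on the level sets of $\Theta$.

**Lemma 4.2.** *Let $h$ be a splitting level. There are functions $\alpha_j^0,\alpha_j,\beta_j=O(e^{C|z|})$, independent of $Z$, such that*
$$R^0(z,z')=\sum_j\alpha_j^0(z')\beta_j(z)-\sum_{i,j\in\Lambda}\alpha_i(z')\Omega^0_{ij}\beta_j(z)$$
*satisfies $\|R-R^0\|_1\le Ce^{-ct}$ on $L^2(|z|\le\varepsilon t)$. Here $c>0$ does not depend on the small numbers $\varepsilon,\eta$.*

*Proof.* Choose $\lambda$ near $\kappa_-$ and $\kappa$ near $\kappa_+$, different from all $k_j$, with $\Theta(\lambda)<h<\Theta(\kappa)$. By (2.4) and the splittings we can write
$$(\psi_i^*\mathbf 1_{k_i<\lambda})_i=\alpha^0+\alpha,\qquad(\psi_j\mathbf 1_{k_j>\kappa})_j=\beta^0+\beta ,$$
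where $\alpha^0\in\mathcal V$, $\beta^0\in\mathcal V^\perp$, $\alpha|_H=0$ and $\beta|_L=0$. We take these decompositions linear in $(\psi^*_i)$ and $(\psi_j)$.

Move the $k$-line to $\kappa$ and then the $l$-line to $\lambda$. This is allowed because $\hat k(s)$ is close to $k_*$. Using (2.4) and $\alpha^0\Omega=-\alpha^0$, we get
$$\begin{aligned}R={}&\int_\lambda\!\int_\kappa\psi\,\omega\,\psi^*\,dk\,dl+\sum_j\beta_j\int_\lambda\omega_j\psi^*\,dl-\sum_i\alpha_i\int_\kappa\psi\,\omega(k_i,k)\,dk\\&-\sum_{i,j}\alpha_i\Omega_{ij}\beta_j+\sum_j\alpha_j^0\beta_j .\end{aligned}$$
The first four expressions are sums or integrals of rank-one kernels carrying a factor $E(l;Z)/E(k;Z)$. In each of them $\Theta(\operatorname{Re}l)<\Theta(\operatorname{Re}k)$, except in the double residues with $i,j\in\Lambda$. By (3.1), all the other terms have trace norm $O(e^{-ct+C(\varepsilon+\eta)t})$. Finally, $\mu_I-\mu_I^0=O(e^{-ct})$. ∎

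### 4.2. Perturbations behind a wavefront

A V-shape wave differs from its limit along whole half-lines, so we also need non-localized perturbations.

Let $p\le k_1$ and $q\ge k_M$ satisfy $p<k_*<q$, and put $\varrho=r+(p+q)s$. Let $u_0$ be admissible and $v=u_0-u_A$. Assume:

- **(F1)** In each half-plane $\pm s\ge0$ we have $u_0=u_\pm+O(e^{-\delta|z|})$, where $u_\pm$ is a soliton solution with all parameters at most $q$.
- **(F2)** $v=O(e^{-\delta\varrho_+})$.

Take $1\gg\varepsilon_1\gg\varepsilon_2\gg\varepsilon_3\gg\eta$ and put $s_1=\varepsilon_1t$. Let $\chi$ be a fixed smooth cutoff in the variable $\varrho-\varepsilon_2t$, equal to 1 for $\varrho\le\varepsilon_2t-1$ and to 0 for $\varrho\ge\varepsilon_2t$. Part (b) below also uses:

- **(F3)** $v=O(e^{-\delta(\varrho+\delta s)_+})$ for $s\ge0$.
- **(F4)** For $s\le0$, the heat equation with potential $u_-$ has solutions $\psi^-(k)$ such that $\psi^-/E(k)$ is a polynomial of degree $N$ in $k$. The coefficients of $(\psi^--\psi)/E(k)$ and their $r$-derivatives are $O(e^{-\delta\varrho_+})$, and $\psi^-_M:=\psi^-(k_M)\ge0$.
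- **(F5)** The pairing $S_A=\langle\psi_1^*,\psi_M\rangle$ is finite. Moreover
$$S_t=\big\langle\psi_1^*,\;U_{u_0}(s_1,-s_1)\,[\chi\psi_M^-+(1-\chi)\psi_M]\big\rangle$$
converges exponentially to a limit $S$.

**Proposition 4.3.** *Assume (F1) and (F2).*

*(a) If $\Theta(p)<\Theta(q)$, then $\tau[u_0]/\tau[u_A]=1+O(e^{-ct})$.*

*(b) Suppose that $p=k_1$, $q=k_M$ and $\Theta(k)-\Theta(p)=-(k-p)(k-m)(k-q)$ with $p<m<q$. If (F3)–(F5) hold, then*
$$\tau[u_0]/\tau[u_A]=1-\Omega_{1M}(S-S_A)+O(e^{-ct}).$$

*Proof. Step 1: truncation.* Let $v_t=\chi(u_--u_A)$ for $s<-s_1$, and $v_t=v\mathbf 1_{\varrho\le\varepsilon_3t}$ for $s\ge-s_1$. Put $f_t=u_A+v_t$. Then $|u_0-f_t|\le Ce^{-ct}w$, so Lemma 2.1 lets us replace $u_0$ by $f_t$.

Set $\lambda=p-\eta$ and $\kappa=q+\eta$. The wave functions of $u_\pm$ at $\kappa$ are positive and comparable to $E(\kappa)$. By (F1) and the Feynman–Kac formula,
$$U_{f_t}(s,s')E(\kappa)\le CE(\kappa)\exp\big(Ce^{-ct}(s-s')\big). \tag{4.2}$$

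*Step 2: factorization.* We have $R(z,z')=B(z)\cdot B^*(z')$ in the space $\bigoplus_IL^2(\mathbb R_+,\mu_I(Z)\,d\xi)$, where
$$B=\int\frac{\psi(k;z)\,e^{-(k-k_*)\xi}}{E(k;Z)P_I(k)}\,dk,\qquad B^*=\int\psi^*(l;z)E(l;Z)P_I(l)\,e^{(l-k_*)\xi}\,dl .$$
We claim that, for $\varrho\le\varepsilon_2t$,
$$\|B\|\le Ce^{-\theta_z(\kappa)}\min(1,e^{s+Ct}),\qquad\|B^*\|\le Ce^{\theta_z(\lambda)}\min(1,e^{Ct-s}). \tag{4.3}$$
If $\hat k(s)\le q$, use the line $\operatorname{Re}k=\kappa$ in $B$. Otherwise $-s\ge3t(q-k_*)-\eta t$, and we use the line $\operatorname{Re}k=\hat k(s)+\eta$. For real $k\in[\kappa,\hat k(s)+\eta]$,
$$\theta_z'(k)\ge t\Big(X+\frac{Y^2}3\Big)-3t(q-k_*)^2+(q-p)|s|-\varrho-C\eta t\ge(k_*-p)|s| .$$
Integrating this inequality proves the first bound, with room for an extra factor $|k|$ in the integrand. The second bound is symmetric.

Apply (3.2) to compact truncations of $v_t$. Remove the truncation first in $r$ and then in $s$, using (4.2) and (4.3). This gives
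$$\frac{\tau[f_t]}{\tau[u_A]}=\det(1+\mathcal K),\qquad\mathcal K=\int v_t\,B^*\otimes\Phi\,dz,\qquad\Phi=B+U_{f_t}v_tB .$$
On the support of $v_t$ we have $\|\Phi\|\le Cte^{-\theta_z(\kappa)}$ for $s\le s_1$, and for all $s$
$$\|B^*\|\|\Phi\|\le Ct\exp\Big(t\big(\Theta(p)-\Theta(q)\big)+C\eta t+(\kappa-\lambda)\varrho-\tfrac12(|s|-Ct)_+\Big). \tag{4.4}$$
In case (a) this yields $\|\mathcal K\|_1=O(e^{-ct})$, which proves (a). In case (b) it yields $\|\mathcal K\|_1\le Ce^{C\varepsilon_2t}$.

*Step 3: reduction to rank one.* By (F3) and (4.4), the region $s>s_1$ contributes $O(e^{C\varepsilon_2t-\delta^2\varepsilon_1t})$ to $\mathcal K$.

Fix $\lambda'$ slightly above $k_1$ and $\kappa'$ slightly below $k_M$, independently of the small parameters. Then $\Theta(\lambda')<\Theta(p)<\Theta(\kappa')$. For $s\le s_1$, moving the $l$-line to $\lambda'$ gives
$$B^*=-\psi_1^*\,\mathbf e^*+O(e^{\theta_z(\lambda')}),\qquad \mathbf e^*=E_1(Z)P_I(k_1)e^{(k_1-k_*)\xi}.$$
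The remainder contributes $O(e^{-c_0t+C\varepsilon_1t})$ to $\mathcal K$, with $c_0>0$ fixed. By (4.1),
$$\det(1+\mathcal K)=1-\mathbf e^*\cdot\mathbf g+O(e^{-ct}),\qquad\mathbf g=\int_{s<s_1}\psi_1^*v_t\Phi\,dz. \tag{4.5}$$

*Step 4: evaluation of $\mathbf g$.* Everywhere $|\psi_1^*|E(\kappa)\le Ce^{(\kappa-p)(\varrho+\eta s)}$. By (2.4) and irreducibility, $\psi_1^*$ is also a linear combination of the other $\psi_j^*$. So by (2.2), $|\psi_1^*|\le C/E_M$ when $s\le0$ and $\varrho\le(k_2-k_1)|s|$. These two bounds give
$$\int_\Sigma|\psi_1^*|E(\kappa)\,dz\le Ce^{C\varepsilon_3t}, \tag{4.6}$$
where $\Sigma=\{s<-s_1,\ \varrho\le\varepsilon_2t\}\cup\{|s|\le s_1,\ \varrho\le\varepsilon_3t\}$.

Define $B^-$ like $B$, with $\psi^-$ in place of $\psi$. For $s\le-s_1$ put $\tilde\Phi=B+\chi(B^--B)$. It solves the heat equation with potential $f_t$ up to the source
$$[\partial_s-\partial_r^2,\chi](B^--B)+\chi(1-\chi)(u_--u_A)(B^--B).$$
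This source is supported in $\Sigma$. By (F4), it is $O(e^{-\delta\varepsilon_2t})$ times the first bound in (4.3).

Continue $\tilde\Phi$ to $s>-s_1$ by $U_{f_t}$. Then (4.2) gives $\|\Phi-\tilde\Phi\|\le Cte^{-\delta\varepsilon_2t}e^{-\theta_z(\kappa)}$ for $s\le s_1$. Replace $\Phi$ by $\tilde\Phi$ in $\mathbf g$, and integrate by parts against the adjoint solution $\psi_1^*$ in $s<-s_1$. Since $\varepsilon_3\ll\varepsilon_2$, estimate (4.6) gives
$$\mathbf g=\langle\psi_1^*,\chi(B^--B)\rangle\big|_{s=-s_1}+\int_{|s|<s_1}\psi_1^*v_t\tilde\Phi\,dz+O\big(e^{-ct}/E_M(Z)\big).$$

At $s=-s_1$ move the $k$-line to $\kappa'$. Up to $O(e^{-\theta_z(\kappa')})$, we get $B=\psi_M\mathbf e$ and $B^-=\psi_M^-\mathbf e$, where
$$\mathbf e=E_M(Z)^{-1}e^{-(k_M-k_*)\xi}\operatorname{Res}_{k_M}P_I^{-1}.$$
The potentials are bounded, so these remainders contribute $O(e^{-c_0t+C\varepsilon_1t}/E_M(Z))$ to $\mathbf g$. By Duhamel's formula, the main terms add up to $(S_t'-S_A)\mathbf e$, where $S_t'$ is $S_t$ with $f_t$ in place of $u_0$.

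The integrand of $S_t$ has constant sign and $f_t-u_0=O(e^{-ct})$. Hence $S_t'=S_t(1+O(e^{-ct}))$. Finally $\mathbf e^*\cdot\mathbf e=\Omega_{1M}$, so (4.5) proves (b). ∎

## 5. Main results

### 5.1. Localized perturbations of soliton solutions

**Theorem 5.1.** *Let $u_0=u_A+v$, with $v$ localized and of any size. Let $X+Y^2/3>0$, and suppose that a splitting level exists. This is so whenever $X+2k_jY\ne3k_j^2$ for all $j$. Then $u$ converges along $(X,Y)$ to $u_{AD}$, where $D$ is a positive diagonal matrix with at most three entries different from 1.*

The matrix $D$ may depend on the velocity. For one line-soliton, the excluded velocities on the crest are those of the two fronts across which the phase shift jumps [7].

*Proof.* For bounded, compactly supported $f$, put $F(f)=\det(1+T_fR^0)$ and $\|f\|_*=\int\sup_r|f|\,ds$. Let $v_\rho=v\mathbf 1_{|z|\le\rho}$. We have $\|T_{v_{\varepsilon t}}\|\le Ce^{C\varepsilon t}$. For small $\varepsilon$, Proposition 3.1, Lemma 4.2 and (4.1) therefore give
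$$\tau[u_A+v_{\varepsilon t}]/\tau[u_A]=F(v_{\varepsilon t})+O(e^{-ct}). \tag{5.1}$$

The kernel $R^0$ is invariant under translation of $Z$ along $(X,Y,1)$. For fixed $f$ and $Z$, the same argument shows that $F(f)$ is the limit of $\tau[u_A+f]/\tau[u_A]$ along this direction. By Hölder's inequality, $F(f)F(-f)\ge1$ and $\ln F$ is convex.

Since $R^0$ has rank at most $M$ and $U_{u_A+f}\le e^{\|f\|_*}U_A$, we have for real $\beta$
$$F(f+\beta f')\le C(1+|\beta|)^{2M}e^{M|\beta|\|f'\|_*}.$$
The slopes of a convex function are bounded by its growth rates at infinity. Hence, uniformly in $Z$,
$$|\ln F(f+f')-\ln F(f)|\le M\|f'\|_* .$$
So $F(v_\rho)$ converges exponentially, as $\rho\to\infty$, to a function $F_\infty(Z)$ that lies between two positive constants. By (5.1) and Lemma 2.1,
$$\tau[u_0]/\tau[u_A]=F_\infty+O(e^{-ct}).$$

It remains to identify $F_\infty$. The block $-\Omega^0_{\Lambda\Lambda}$ is a projection onto a fixed subspace $\mathcal W\subset\mathbb R^\Lambda$. If $\mathcal W$ is zero or the whole space, then $F_\infty$ is constant. Otherwise $\mathcal W$ has dimension one or codimension one, since $|\Lambda|\le3$. All differences of projections onto $\mathcal W$ then have rank at most one. So $F(v_\rho)$, and hence $F_\infty$, is an affine function of the block.

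Suppose that $\mathcal W=\mathbb R\mathbf v$. The rows of the block are $b_i\mathbf v$, and $F_\infty=\gamma_0+\sum_i\gamma_ib_i$.

- If $\mathbf v_i\neq0$, then $b_i$ is a multiple of $\Omega^0_{ii}=-\sum_{I\ni i}\mu_I^0$.
- If $\mathbf v_i=0$, take a generic ray in the $(x,y)$-plane on which $E_i$ outgrows the other $E_j$, $j\in\Lambda$. By (2.3), $b_i$ is unbounded on this ray and outgrows the other $b_j$. Since $F_\infty$ is bounded, $\gamma_i=0$.

In codimension one, the same argument applies to the columns of $1+\Omega^0_{\Lambda\Lambda}$, with rays on which a given $E_j$ is smallest.

In both cases $F_\infty=\sum_Ic_I\mu_I^0$, where $c_I$ depends only on $I\cap\Lambda$. This set is a single index or the complement of one. Each such set that occurs is dominant on some ray, so $c_I>0$. We can therefore write $c_I=c\prod_{j\in I\cap\Lambda}d_j$ with $d_j>0$. Put $d_j=1$ for $j\notin\Lambda$ and $D=\operatorname{diag}(d_j)$. Then $\tau_AF_\infty$ is a constant multiple of $\tau_{AD}(1+O(e^{-ct}))$, and (Q2) completes the proof. ∎

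### 5.2. V-shape initial waves

Let $u_\pm=2\partial_x^2\ln(1+E(p_\pm)/E(q_\pm))$ be two distinct line-solitons, with $a_\pm=q_\pm-p_\pm>0$. Assume $p_++q_+\le p_-+q_-$, which is the orientation used in [3]. Consider
$$u_0=u_+\mathbf 1_{y\ge0}+u_-\mathbf 1_{y<0}+v_0,\qquad v_0\ \text{localized}.$$
The data of [3] have $v_0=0$. Smoothing the corner gives a particular $v_0$.

**Theorem 5.2.** *(i) Let $q_+<p_-$, and write $(k_1,k_2,k_3,k_4)=(p_+,q_+,p_-,q_-)$. Along the velocity of the crossing point, $u$ converges to the O-type solution with*
$$\tau=1+\frac{E_1}{E_2}+\frac{E_3}{E_4}+\frac{(k_3-k_1)(k_4-k_2)}{(k_4-k_1)(k_3-k_2)}\frac{E_1E_3}{E_2E_4}. \tag{5.2}$$

*(ii) Let $p_-<q_+$, and put $\iota_+=\mathbf 1_{q_+<q_-}$ and $\iota_-=\mathbf 1_{p_+<p_-}$. There is a $\gamma>0$ such that $u$ converges to the soliton solution with*
$$\begin{aligned}\tau_\gamma={}&1+\iota_+\frac{E(p_+)}{E(q_+)}+\iota_-\frac{E(p_-)}{E(q_-)}\\&+\frac{a_+a_-\gamma}{q_--p_+}\frac{E(p_+)}{E(q_-)}+\frac{\iota_+\iota_-}{\gamma(q_+-p_-)}\frac{E(p_-)}{E(q_+)}\end{aligned} \tag{5.3}$$
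*along every velocity*
$$(X,Y)=\big(-p_+q_--m(p_++q_-),\ p_++q_-+m\big),\qquad p_+<m<q_- .$$
*If $v_0=0$, then*
$$\gamma=\int_{-\infty}^\infty\frac{dx}{(e^{p_+x}+e^{q_+x})(e^{-p_-x}+e^{-q_-x})}. \tag{5.4}$$

When $\iota_+=\iota_-=1$, the solution (5.3) is of $(3142)$-type. The values $p_-\le m\le q_+$ then cover the whole Mach stem and both of its triple points. Otherwise (5.3) is a Y-soliton, whose vertex corresponds to $m=q_+$ or $m=p_-$.

*Proof.* (i) Take (5.2) as $u_A$, with $p=k_1$ and $q=k_4$. At the crossing velocity, $\Theta(k_1)=\Theta(k_2)$ and $\Theta(k_3)=\Theta(k_4)$. Rolle's theorem gives $k_1<\kappa_-<k_2<k_3<\kappa_+<k_4$, so $\Theta(p)<\Theta(q)$.

By (2.2), for $\varrho\ge0$ we have $E_3/E_4\le e^{-a_-\varrho}$ if $s\ge0$, and $E_1/E_2\le e^{-a_+\varrho}$ if $s\le0$. This gives (F2), and Proposition 4.3(a) applies.

(ii) At least one of $\iota_\pm$ equals 1. The symmetry $y\to-y$, $k\to-k$ exchanges them, so we may assume $\iota_+=1$. Take (5.3) as $u_A$, with $\gamma$ still to be chosen, and let $p=p_+$ and $q=q_-$. The function $E(q_+)E(q_-)\tau_\gamma$ has the form $\tau_A$ with $N=2$, because its positive coefficients satisfy the Plücker relation.

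For $s\ge0$, (2.2) gives
$$\tau_\gamma=\Big(1+\frac{E(p_+)}{E(q_+)}\Big)\Big(1+O\big(e^{-(q_--q_+)(\varrho+a_+s)}\big)+O(e^{-\delta|z|})\Big). \tag{5.5}$$
For $s\le0$ and $\varrho\ge0$, the terms of $\tau_\gamma$ other than $1+\iota_-E(p_-)/E(q_-)$ have weight $O(e^{-\delta\varrho})$. If $\iota_-=0$, then $E(p_-)/E(q_-)=O(e^{-\delta\varrho})$ there as well. This proves (F1)–(F4), with $\psi^-$ equal to $k-q_+$ times the wave function of $u_-$.

To prove (F5), introduce
$$\phi_\pm^*=\frac1{E(p_\pm)+E(q_\pm)},\qquad\phi_\pm=E(p_\pm)E(q_\pm)\phi_\pm^*,$$
$$f=a_+\gamma E(p_+)+\iota_-E(p_-),\qquad g=\frac1{E(q_+)}+\frac{a_-\gamma}{E(q_-)} .$$
The definitions in Section 2.2 give
$$\psi_M=c_1f/\tau_\gamma,\qquad\psi_M^-=c_1\phi_-,\qquad\psi_1^*=c_2\,g/\tau_\gamma,$$
with $c_1=a_-(q_--q_+)$ and $c_2=-1/(q_--p_+)$. Since $fg=-\gamma\,\partial_r\tau_\gamma$, we find $S_A=c_1c_2\gamma$.

We claim that
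$$S_t=c_1c_2\big\langle\phi_+^*,U_{u_0}(s_1,-s_1)\phi_-\big\rangle+O(e^{-ct}). \tag{5.6}$$
In estimating the errors we may drop $v_0$, since this changes $U_{u_0}$ by a factor of at most $e^{\|v_0\|_*}$. For one line-soliton, (3.3) equals $U_0$ plus $a_\pm\phi_\pm(z)\phi_\pm^*(z')$ times a difference of two Gaussian distribution functions. Hence
$$U_{u_\pm}(z,z')\le U_0(z,z')+a_\pm\phi_\pm(z)\phi_\pm^*(z'). \tag{5.7}$$

Fix $k$ with $\max(p_+,p_-)<k<q_+$. At $s=-s_1$, the error $(1-\chi)|f/\tau_\gamma-\phi_-|$ is supported in $\varrho\ge\varepsilon_2t-1$. By (2.2) it is $O(e^{-\delta\varrho}\phi_-)$ if $\iota_-=1$, and $O(e^{-\delta\varrho}\min\{E(k),E(q_-)\})$ if $\iota_-=0$. At $s=0$ we have $\phi_-\le E(k)$. So by (5.7), this error propagates to $O(e^{-ct}E(k))$ at $s=0$.

Next, (5.7) gives $U_{u_+}(s_1,0)E(k)\le E(k)+C\phi_+$. At $s=s_1$, (2.2) and (5.5) give
$$|g/\tau_\gamma-\phi_+^*|\le C\phi_+^*\,e^{-\delta(\varrho+a_+s)_+}.$$
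The pairing $\langle\phi_+^*,E(k)\rangle=Ce^{(k-p_+)(k-q_+)s_1}$ is exponentially small. The product $\phi_+^*\phi_+$ is a $\operatorname{sech}^2$ profile centred where $\varrho+a_+s=(q_--p_+)s_1$. Both replacement errors are therefore exponentially small, and (5.6) follows.

The functions $\phi_-$ and $\phi_+^*$ solve the heat equation for $u_-$ and the adjoint equation for $u_+$, respectively. Increasing $s_1$ thus changes the logarithm of the pairing in (5.6) by at most $\|v_0\mathbf 1_{|s|>s_1}\|_*$. So the pairing converges exponentially to a positive limit, which does not depend on $\gamma$. For $v_0=0$ it equals the integral (5.4).

Choose $\gamma$ to be this limit. Then $S=S_A$, and Proposition 4.3(b) completes the proof. ∎

We can now compare the exact limits with the values fitted in [3].

**The case (a).** Here $p_\pm=-\frac34$, $q_+=\frac14$ and $q_-=\frac54$, and (5.4) gives $\gamma=\pi/4$. The $[1,3]$-soliton is not shifted, and the $[1,4]$-soliton is shifted by $\frac12\ln\frac\pi4\approx-0.121$. The fitted shifts were $-0.0079$ and $-0.120$. The case (b) is of the reflected type.

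**The case (c).** Here $(k_1,\dots,k_4)=(-\frac32,-\frac12,\frac12,\frac32)$, and $\gamma=\frac14\int e^x\operatorname{sech}^2x\,dx=\pi/4$. The limit has
$$A=\begin{pmatrix}1&6/\pi&0&-6/\pi\\0&0&1&2/\pi\end{pmatrix}.$$
The fitted entries were $1.92$, $-1.96$ and $0.64$.

**The case (d).** By (5.2), the two incident solitons have no shift in the limit.

**The cases (e) and (f).** Only qualitative agreement with a solution containing a "virtual" soliton was found in [3]. By (5.3), the limit at the triple point is an exact Y-soliton. In the case (e), its legs are $[2,3]$ and $[3,4]$ above the vertex and $[2,4]$ below it.

### 5.3. X-shape initial waves

Let $u_0$ be the sum of two non-parallel line-solitons through the origin and a localized function. Assume that the four parameters $k_1<\dots<k_4$ are distinct.

**Theorem 5.3.**

*(i) For the solitons $[1,2]$ and $[3,4]$, $u$ converges along the crossing velocity to the O-type solution (5.2).*

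*(ii) For the solitons $[1,3]$ and $[2,4]$, $u$ converges to a T-type solution along the velocity of each of the four vertices of the box, and along every other velocity allowed in Theorem 5.1. The phases may depend on the velocity.*

*(iii) For the solitons $[1,4]$ and $[2,3]$, $u$ converges along the crossing velocity to a P-type solution, provided that $\Theta'(k_1)\Theta'(k_4)\ne0$.*

*Proof.* In (i) and (iii), only three of the four terms of the two-soliton $\tau$-function matter in a given half-plane $\pm s\ge0$. The fourth has weight $O(e^{-\delta|z|})$. Choosing the two phases so that those three coefficients are equal gives the solutions $u_\pm$ of (F1).

(i) The proof of Theorem 5.2(i) now applies unchanged.

(ii) Consider
$$\tau_A=(E_1+E_3)(E_2+E_4)+c_1E_1E_3+c_2E_2E_4 .$$
This is a T-type $\tau$-function when $c_1,c_2>0$ and $c_1c_2$ has the positive value fixed by the Plücker relation. The chords $[1,3]$ and $[2,4]$ of the parabola $(k,k^2)$ cross. So the exponents of the last two terms lie inside the parallelogram spanned by the other four. Hence $u_0-u_A$ is localized, and Theorem 5.1 applies. At a vertex, three of the four values $\Theta(k_j)$ coincide. Their common value is a splitting level, since $H\cup L$ has only one element.

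(iii) By reflection, assume $k_2+k_3<k_1+k_4$. Take $u_A=u_+$ and write $\Theta(k)-\Theta(k_1)=-(k-k_1)(k-m)(k-k_4)$. We have
$$0<(k_2-k_1)(k_4-k_2)<(k_3-k_1)(k_4-k_3),$$
so $\Theta(k_2)=\Theta(k_3)$ forces $m>k_3$. By hypothesis $m\ne k_4$.

Let $p=k_1$ and $q\ge k_4$. Then $v=O(e^{-\delta|z|})$ for $s\ge0$. For $s\le0$ and $\varrho\ge0$, both $E_1/E_4$ and $E_2/E_3$ are $O(e^{-\delta\varrho})$. So (F2)–(F4) hold, with $\psi^-$ the wave function of $u_-$.

If $m>k_4$, take $q=\kappa_+$. Then $\Theta(p)<\Theta(q)$, and Proposition 4.3(a) gives convergence to $u_+$.

If $m<k_4$, take $q=k_4$ and write
$$A=\begin{pmatrix}1&0&0&-b\\0&1&a&0\end{pmatrix},\qquad \nu=\sum_{I\ni1}\mu_I=-\Omega_{11}.$$
Section 2.2 gives $\psi_1=b\psi_4$, $\Omega_{14}=b\nu$ and $\psi_1\psi_1^*=\partial_r\nu$. Hence $S_A=-1/b$.

The functions $\psi_1^*<0$ and $\psi_4>0$ are comparable to their counterparts for $u_-$. Replacing $\chi$ by 1 in $S_t$ therefore costs at most $C\int(1-\chi)|\partial_r\nu|\,dr=O(e^{-ct})$. As in the proof of Theorem 5.2, the pairing $\langle\psi_1^*,U_{u_0}(s_1,-s_1)\psi_4^-\rangle$ converges exponentially to some $S<0$. Proposition 4.3(b) then gives
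$$\tau[u_0]/\tau[u_A]=1+(b|S|-1)\nu+O(e^{-ct}).$$
Multiplying $\tau_A$ by the main term replaces $E_1$ by $b|S|E_1$. The result is again of P-type. ∎

Parts (i) and (ii) contain the cases (g) and (h) of [3], and part (iii) contains its cases (i) and (j).

We have not treated the critical V-shape $q_+=p_-$, X-shapes with coinciding parameters, or the borderline case excluded in Theorem 5.3(iii). The exceptional velocities of Theorem 5.1 and the radiation region $X+Y^2/3\le0$ are also not covered.
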